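\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ind}{\mathbf{1}}
\allowdisplaybreaks

\begin{document}

\title{Nearly optimal robust estimation of general Gaussian mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A mixture of a fixed number $k$ of high-dimensional Gaussian distributions is estimated from a sample in which an adversary has replaced a fraction $\eps$ of the observations. We construct a polynomial-time density estimate whose total variation error is $\eps$ times a power of $\log(1/\eps)$, which is optimal up to the logarithmic factor. The mixing weights are unrestricted and the components need not be separated. The size of the means and the conditioning of the covariance matrices affect only the running time, and only through their logarithms. The best previous error at this level of generality was $\eps^{c_k}$ for a small $c_k>0$. Our estimate tracks the mixture as artificial noise is gradually withdrawn from the data, taking a higher-order Newton step at each noise level. Starting values for each step are extracted from the previous one by solving bivariate moment problems.
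\end{abstract}

\textbf{Keywords:} Gaussian mixtures, robust estimation, Newton step, many parameters

\textbf{JEL Classification:} C13, C14, C38, C63

\section{Introduction}

Finite Gaussian mixtures, which go back to \citet{Pearson}, are the standard model for a population made up of unobserved groups. With $G_i$ denoting the $N(\mu_i,\Sigma_i)$ density on $\mathbb{R}^d$, the model is
\begin{equation}\label{model}
M=\sum_{i=1}^k w_iG_i,\qquad w_i\ge0,\qquad \sum_{i=1}^kw_i=1,
\end{equation}
where the weights, means and covariance matrices are all unknown. We regard $k$ as fixed and $d$ as large. This paper shows that (\ref{model}) can be estimated in polynomial time with nearly the greatest possible resistance to outliers.

In the tradition of \citet{Huber}, suppose that a fraction $\eps$ of the sample is arbitrary. Distributions within total variation distance of order $\eps$ cannot then be told apart, so an error of that order is unavoidable. Minimum distance estimates of the type in \citet{Yatracos} attain it, but they require a search that is exponential in $d$. The question is how much accuracy must be given up for the sake of computation.

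For clean data, polynomial-time estimates of (\ref{model}) were given by \citet{MV} and \citet{BS}. Sharp rates have since been obtained in special cases, see \citet{Doss} and \citet{HeCheng} for identity covariance matrices and \citet{ComptonLi} for $d=1$. Computationally efficient robust estimation began with \citet{DKKLMS} and \citet{LRV}. The first of these papers achieves error $\eps$, up to logarithms, for a single Gaussian and for spherical mixtures. Unrestricted covariance matrices proved much harder. Well separated mixtures were treated by \citet{BDHKKK}, two equally weighted components by \citet{Kane}, and general $k$ by \citet{LM21} and \citet{BDJKKV}. The last paper covers arbitrary mixtures, with error $\eps^{c_k}$ for a small exponent $c_k>0$.

The closest work to ours is \citet{LM22}, who reduce the error to $\eps$ times a power of $\log(1/\eps)$. They need a lower bound on the mixing weights, together with either two-sided bounds on the component variances or separation between components. To our knowledge it has remained open whether this error can be attained without such conditions. Small weights are a real obstacle. A component whose weight lies between $\eps$ and $\eps^{c_k}$ is too heavy to ignore, yet existing initial estimates may miss it altogether.

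We approach the problem through the idea that \citet{Gupta} develops for spatial autoregressions with many parameters, and which descends from \citet{LeCam}. A global search is replaced by a Newton step from a crude but computable initial estimate. The initial error then enters only through a remainder of higher order, which must be controlled as the dimension grows. As \citet{Gupta} notes, following \citet{Robinson}, the initial estimate may converge much more slowly than the final one. In our setting the contamination level takes the place of sampling error, and the remainder has to be free of $d$.

Our construction has three parts. The first is a higher-order Newton step that converts crude estimates of the components into a nearly optimal estimate of the density. It uses the class of polynomial multiples of Gaussians introduced by \citet{LM22}, and we extend their result that finitely many moments control total variation on this class to arbitrary configurations of Gaussians. The second part goes in the opposite direction. From a density estimate with error $\eta$ it recovers component $i$ with error a power of $\eta/w_i$, so that light components are retained. The third part alternates these two operations while Gaussian noise, added by the statistician, is halved repeatedly. At the outset the noise is so large that the mixture is essentially a known Gaussian, and no outside initial estimate is needed. In particular we use neither clustering of the sample nor sum-of-squares relaxations.

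Several of our tools are borrowed. Generating functions and differential operators that annihilate components were used by \citet{LM21}, and Hilbert's basis theorem by \citet{BS}. The quantitative form of the latter argument follows \citet{FY}. Recovery from low-dimensional restrictions is related to \citet{MV}, and our way of matching the restrictions is the local decoding device of \citet{STV}. Passing starting values between noise levels appears in \citet{GKL}, for clean spherical mixtures. The control of outliers through second moments is from \citet{DKKLMS}.

The following notation is used throughout. Distributions are identified with their densities, $\|\cdot\|_1$ is the $L^1$ norm (twice total variation), and $h[\psi]$ is the integral of $\psi$ against a function or measure $h$. The Euclidean and spectral norms are written $\|\cdot\|$ and the Frobenius norm $\|\cdot\|_{\Fr}$. For a Gaussian $H$, $\|\cdot\|_H$ is the norm of $L^2(H)$ and $\Pi_j^H$ is the orthogonal projection onto polynomials of degree at most $j$. For $H=N(\mu_H,\Sigma_H)$ and $G=N(\mu,\Sigma)$ put
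\begin{equation}\label{Delta}
\Delta_H(G)=\big\|\Sigma_H^{-1/2}(\mu-\mu_H)\big\|+\big\|\Sigma_H^{-1/2}(\Sigma-\Sigma_H)\Sigma_H^{-1/2}\big\|_{\Fr}.
\end{equation}
This is affine invariant and is defined for any symmetric $\Sigma$. We write $|P|_\infty$ for the largest modulus of a coefficient of a polynomial $P$, and $F_{\le j}$ for the Taylor polynomial of $F$ of degree $j$ at the origin. Finally $L=\log(1/\eps)$, and $C,c$ are generic positive constants that depend only on $k$ unless stated otherwise.

\section{Newton steps along a smoothing path}\label{sec:est}

Define the integers
\[
m_0=2\cdot4^k,\qquad K=4^k(4^k+2),\qquad N=(K+1)^{2k},\qquad D=4N,\qquad b=(2N+1)m_0+N,
\]
and let $m\ge D$ be the integer, depending only on $k$, supplied by Lemma \ref{tail}. Given observations $Y_1,\ldots,Y_n$, draw independent $N(0,I)$ vectors $Z_1,\ldots,Z_n$ and set $Y_{ts}=Y_t+s^{1/2}Z_t$ for $s>0$. The model for these smoothed data is $M_s=\sum_iw_iG_{is}$, where $G_{is}=N(\mu_i,\Sigma_i+sI)$. Let $P_s$ be their empirical distribution, and for $v\in[0,1]^n$ let $P_{s,v}$ put mass $v_t/n$ at $Y_{ts}$.

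For a tuple $A=(A_1,\ldots,A_k)$ of Gaussians, repetitions allowed, an \emph{expansion} at $A$ is a function
\begin{equation}\label{expansion}
g=\sum_{a=1}^kA_ap_a,\qquad p_a\text{ a real polynomial of degree at most }D,\qquad \|p_a\|_{A_a}\le2.
\end{equation}
Let $\bar A=\sum_aA_a$. Let $\phi$ be the vector of the functions $A_ah/\bar A$, where $a=1,\ldots,k$ and $h$ runs through an $L^2(A_a)$-orthonormal basis of the polynomials of degree at most $m$. Its length is $\nu=k\binom{d+m}{m}$. Consider the convex criterion
\begin{equation}\label{criterion}
\mathcal{Q}(g,v)=1-P_{s,v}[1]+\big\|P_{s,v}[\phi]-g[\phi]\big\|+\big\|P_{s,v}[\phi\phi^\top]-g[\phi\phi^\top]\big\|,
\end{equation}
where $g$ is an expansion at $A$, $v\in[0,1]^n$, and $v_t=0$ whenever $\|\phi(Y_{ts})\|^2>\nu/\eps$. The \emph{one-step estimate} $\hat g_s(A)$ is the first element of any pair $(g,v)$ that minimizes (\ref{criterion}) to within $\eps$.

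To explain the name, take polynomials of degree two and replace $\bar A$ by an initial mixture density. Then (\ref{expansion}) describes the linearized model, $\phi$ spans the scores, and the linear equation $P_s[\phi]=g[\phi]$ is the usual scoring step. We expand to higher order because the initial estimates are poor, and the other terms in (\ref{criterion}) guard against outliers.

Initial estimates are obtained from a generating function. Given a Gaussian $H$, choose affine coordinates in which $H=N(0,I)$ and define $\B_Hh(t)=\int e^{t^\top x-t^\top t/2}h(x)\,dx$. In these coordinates
\begin{equation}\label{theta}
\B_HN(\mu,\Sigma)=e^{\theta},\qquad \theta(t)=\mu^\top t+\tfrac12t^\top(\Sigma-I)t.
\end{equation}
Let $\zeta$ denote a standard complex Gaussian vector in $\mathbb{C}^d$, with $\mathbb{E}|\zeta_1|^2=1$. Call a complex polynomial in two variables an \emph{exponent} if it has degree at most two and no constant term. Put $\Omega=L^{m_0}$.

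Given an expansion $f=\sum_aA_ap_a$ and an integer $R$, we form a list $\mathcal{L}(f)$ as follows. For each nonempty $U\subseteq\{1,\ldots,k\}$ and each $H\in\{A_a:a\in U\}$, compute $\hat F=(\B_H\sum_{a\in U}A_ap_a)_{\le m_0}$ and carry out these steps $R$ times independently, breaking ties by a fixed rule.
\begin{enumerate}
\item Draw one copy $\zeta_0$ of $\zeta$, and $\lceil d^2\eps^{-4}\rceil$ further copies.
\item For each of the further copies $\zeta$, choose weights $\tilde w_j\in[0,1]$ and exponents $\tilde\vartheta_j$ with $|\tilde\vartheta_j|_\infty\le\Omega$ to minimize
\[
\Big|\hat F(x_0\zeta_0+x_1\zeta)-\Big(\sum_{j=1}^k\tilde w_je^{\tilde\vartheta_j(x_0,x_1)}\Big)_{\le m_0}\Big|_\infty ,
\]
searching over an $\eps^2$-net for each of the $6k$ scalar unknowns.
\item For each $\tau\in\{1,\frac12,\frac14,\ldots\}$ with $\tau\ge\eps$, and each $y$ in an $\eps$-net of $\{y\in\mathbb{C}:|y|\le2\Omega\}$, put $\psi(\zeta)=\tilde\vartheta_j(0,1)$. Here $j$ minimizes $|\tilde\vartheta_j(1,0)-y|$ subject to $\tilde w_j\ge\tau$, and $\psi(\zeta)=0$ if there is no such $j$.
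\item For each $(\tau,y)$ form $\hat\theta(t)=\sum_{|\alpha|\in\{1,2\}}\hat c_\alpha t^\alpha/\alpha!$, where $\hat c_\alpha$ is the real part of the average of $\psi(\zeta)\bar\zeta^\alpha$ over the copies. Read off $(\mu,\Sigma)$ from (\ref{theta}), return to the original coordinates and add the pair to $\mathcal{L}(f)$.
\end{enumerate}
For small $\eps$ the list has at most $R\eps^{-3}$ members.

To \emph{select} among expansions $g_1,g_2,\ldots$ at level $s$ means to return one that minimizes, to within $\eps$,
\begin{equation}\label{select}
\mathcal{S}(g)=\max_{j,j'}\big|(g-P_s)[\ind\{g_j>g_{j'}\}]\big|.
\end{equation}

We can now define the estimate. With $\kappa$ and $\beta$ as in the next section, put
\[
\bar\kappa=\kappa d/\eps^2,\qquad s_l=2^{-l}\bar\kappa^2,\qquad J=\lceil3\log_2\bar\kappa\rceil,\qquad R=\lceil\log_2(4kJ/\beta)\rceil .
\]
Begin with $f_0=N(0,s_0I)$. For $l=1,\ldots,J$, subtract $s_lI$ from each matrix in $\mathcal{L}(f_{l-1})$ and keep the pairs whose matrix is positive definite. Compute $\hat g_{s_l}(A)$ for every $k$-tuple $A$ of the resulting Gaussians, and select $f_l$ among these at level $s_l$. (If no pair is kept, set $f_l=f_{l-1}$.) The final estimate $\hat M$ is the positive part of $f_J$, normalized to integrate to one.

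\section{Statistical and computational properties}\label{sec:prop}

Running time counts real arithmetic operations, comparisons, evaluations of elementary functions and Gaussian draws. The probability of failure is denoted $\beta\in(0,1/2)$.

\begin{assumption}\label{a1}
$M$ has the form (\ref{model}), with $\|\mu_i\|\le\kappa$ and $\kappa^{-1}I\preceq\Sigma_i\preceq\kappa I$ for all $i$ and some known $\kappa\ge3$.
\end{assumption}
\begin{assumption}\label{a2}
$X_1,\ldots,X_n$ are independent draws from $M$, and $Y_t=X_t$ for all but at most $\eps n$ indices. These indices and the replacement values may depend on the whole sample.
\end{assumption}
\begin{assumption}\label{a3}
$0<\eps\le1/C_0$ and $n\ge(d/\eps)^{C_0}\log(1/\beta)$, where $C_0$ is a sufficiently large constant depending only on $k$.
\end{assumption}

\begin{theorem}\label{main}
Let Assumptions \ref{a1}--\ref{a3} hold. There is a constant $C$, depending only on $k$, such that $\hat M$ can be computed in time $(n\log\kappa)^C$ and, with probability at least $1-\beta$,
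\[
\|\hat M-M\|_1\le\eps\,\{\log(1/\eps)\}^{C}.
\]
\end{theorem}

Neither the error nor the sample size depends on $\kappa$. Every mixture with nonsingular covariance matrices satisfies Assumption \ref{a1} for some $\kappa$, and for rational parameters $\log\kappa$ can be taken polynomial in their bit length. The upper bound on $\eps$ costs nothing, since for larger $\eps$ every density has error at most $2C_0\eps$. By coupling, the theorem also covers misspecification, in which the data are drawn from any distribution within total variation distance $\eps/2$ of $M$.

Theorem \ref{main} replaces the exponent $c_k$ of \citet{BDJKKV} by one, and removes the conditions on weights, separation and bounded variances under which \citet{LM22} obtain this error. There is evidence that its form cannot be improved. For statistical query algorithms, \citet{DKS} show that the exponent of $d$ must grow with $k$ even for clean data, and that error $O(\eps)$ requires superpolynomial complexity even for $k=1$.

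The theorem rests on two results of separate interest. The first describes a single step.

\begin{theorem}\label{step}
Let Assumptions \ref{a1}--\ref{a3} hold. On an event of probability at least $1-\beta/2$, the following is true for all $s>0$, all tuples $A$ and all $S\subseteq\{1,\ldots,k\}$. If $\delta_i=\min_a\Delta_{A_a}(G_{is})\le c$ for every $i\in S$, then
\[
\|\hat g_s(A)-M_s\|_1\le CL^{2m}\Big(\eps+\sum_{i\notin S}w_i+\sum_{i\in S}w_i\delta_i^{2N}\Big).
\]
\end{theorem}

To see why a high power of the initial error is needed, let $d=1$ and $M=\frac12N(a,1-a^2)+\frac12N(-a,1-a^2)$ with $a$ small. Its distance from $N(0,1)$ is $O(a^4)$, so under contamination the components cannot be located more accurately than $\eps^{1/4}$, in order of magnitude. The quadratic remainder bound of an ordinary Newton step would then give only $\eps^{1/2}$. Notice also that a light component needs a less accurate starting value than a heavy one. The next theorem supplies starting values with just this property.

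\begin{theorem}\label{init}
Let $M$ be any mixture (\ref{model}) with nonsingular covariance matrices, let $\eps\le1/C_0$, and let $f$ be an expansion with $\|f-M\|_1\le\eta$ for some $\eta\ge\eps$. With probability at least $1-k2^{-R}$, for every $i$ with $w_i\ge L^b\eta$ the list $\mathcal{L}(f)$ has a member $\tilde G_i$ such that
\[
\Delta_{G_i}(\tilde G_i)\le\big(L^b\eta/w_i\big)^{1/N}.
\]
\end{theorem}

Applied to $f_J$, Theorem \ref{init} gives a list that locates every component whose weight exceeds $\eps$ by a power of $L$. This threshold is sharp up to the logarithms, because the adversary can delete a component of weight $\eps/2$.

Some limitations should be stated. As in \citet{LM22}, $\hat M$ is an explicit density but not itself a mixture of $k$ Gaussians, and we do not know whether such a mixture with the same error can be found in polynomial time. Singular covariance matrices are not covered. The integer $m$ comes from Hilbert's basis theorem and some constants from compactness, so we obtain an algorithm for each fixed $k$ but no explicit value of $C$. The exponents are too large for numerical work, and we report none.

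\appendix

\section{Proofs of theorems}

By Assumption \ref{a3}, $L$ exceeds any given constant and $\eps$ times any given power of $L$ is small. We use this without comment. Facts (F1)--(F4) and the norm $\|\cdot\|_\B$ are given at the start of Appendix \ref{lemmas}.

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Gamma=L^{2b+4m+2}$. One of the $k+1$ intervals $(\eps\Gamma^j,\eps\Gamma^{j+1}]$, $j=0,\ldots,k$, contains no $w_i$. Let $\eps_*$ be its left endpoint, and define
\[
S=\{i:w_i>\Gamma\eps_*\},\qquad \eta=L^{2m+1}\eps_*.
\]
Then $\sum_{i\notin S}w_i\le k\eps_*<1$, so $S$ is not empty. These quantities are used only in the analysis. We work on the event of Lemma \ref{uniform}, on which Theorem \ref{step} is proved, and show by induction that
\begin{equation}\label{induct}
\|f_l-M_{s_l}\|_1\le\eta,\qquad l=0,\ldots,J.
\end{equation}
For $l=0$, (F3) bounds the left side by $C(\kappa s_0^{-1/2}+\kappa d^{1/2}s_0^{-1})\le\eps$.

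Suppose (\ref{induct}) holds for $l-1$, and write $s=s_l$, so that $s_{l-1}=2s$. For $i\in S$ we have $x_i:=L^b\eta/w_i\le1/L$. The list is built with fresh random draws, so Theorem \ref{init} applies conditionally to $f_{l-1}$ and $M_{2s}$. Except with probability $k2^{-R}\le\beta/(4J)$, it provides $\tilde G_i$ with $\Delta_{G_{i,2s}}(\tilde G_i)\le x_i^{1/N}$ for each $i\in S$.

Let $A_i$ be obtained by subtracting $sI$ from the matrix of $\tilde G_i$. The parameters of $A_i$ and $G_{is}$ differ by the same amounts as those of $\tilde G_i$ and $G_{i,2s}$. If the normalizing matrix in (\ref{Delta}) is replaced by one at least half as large, the value at most doubles. Since $\Sigma_i+sI\succeq\frac12(\Sigma_i+2sI)$, we get $\Delta_{G_{is}}(A_i)\le2x_i^{1/N}\le\frac12$. So the matrix of $A_i$ is at least half that of $G_{is}$. In particular it is positive definite, and $\Delta_{A_i}(G_{is})\le4x_i^{1/N}\le c$.

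Form a $k$-tuple $A$ from the $A_i$, $i\in S$, with repetitions if necessary. For this tuple
\[
w_i\delta_i^{2N}\le Cw_ix_i^2=C\Gamma\eps_*^2/w_i\le C\eps_*,\qquad i\in S.
\]
Theorem \ref{step} gives $\|\hat g_s(A)-M_s\|_1\le CL^{2m}\eps_*$. By Lemma \ref{uniform}(ii), $\|f_l-M_s\|_1\le CL^{2m}\eps_*\le\eta$, which completes the induction.

Because $s_J\le1/\bar\kappa$, (F3) gives $\|M_{s_J}-M\|_1\le Cs_J\kappa d^{1/2}\le\eps$. Taking the positive part of $f_J$ does not increase its distance from $M$, and normalizing at most doubles it. Hence $\|\hat M-M\|_1\le4\eta\le4L^{2m+1}\Gamma^k\eps$.

It remains to account for the computation. The coefficients of $\hat F$ are Gaussian moments of bounded order, and each search in step 2 visits $\eps^{-C}$ points. There are at most $(R\eps^{-3})^k$ tuples at each of the $J$ levels. After expanding the $p_a$ in orthonormal bases, every integral in (\ref{criterion}) and (\ref{select}) is a linear combination of expectations under the $A_a$ of variables with variance at most $C$, by (F1) and (\ref{moments}) below. Medians of Monte Carlo averages give all of these to within $(\eps/d)^C$, with total failure probability at most $\beta/4$. The criterion (\ref{criterion}) is then a convex function on a product of balls and a box, whose diameter and Lipschitz constant are at most $n^C$. Projected subgradient descent minimizes it to the required accuracy in time $n^C$. The total time is $(n\log\kappa)^C$, and the failure probabilities sum to at most $\beta$.
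\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
We work on the event of Lemma \ref{uniform}. Write $e$ for the term in parentheses in the theorem, $P_v=P_{s,v}$ and $M^\circ=\sum_{i\in S}w_iG_{is}$. For $i\in S$ let $H_i$ be a member of $A$ that attains $\delta_i$, and put
\[
g^*=\sum_{i\in S}w_iH_i\,\Pi_D^{H_i}(G_{is}/H_i).
\]
By Lemma \ref{tail}(i) and $D=4N$, $g^*$ is an expansion at $A$ and $\|g^*-M_s\|_1\le Ce$.

Let $T=u^\top\phi$ with $\|u\|=1$. Then $T=\sum_a(A_a/\bar A)q_a$ for polynomials $q_a$ of degree at most $m$ with $\sum_a\|q_a\|_{A_a}^2=1$. By Jensen's inequality and (F1), $\bar A[|T|^r]\le\sum_aA_a[|q_a|^r]\le r^{mr/2}$ for $r\ge2$. If $h$ is $M^\circ$ or an expansion at $A$, then $\int h^2/\bar A\le4k^2$, using Lemma \ref{tail}(i) for $M^\circ$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{moments}
\int|T|^r|h|\le2k(2r)^{mr/2},\qquad r\ge1.
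\end{equation}
Take $r=L+2$ and $\Lambda=C_1L^{m/2}$ with $C_1$ a large constant. Markov's inequality yields
\begin{equation}\label{tails}
\int T^2\ind\{|T|>\Lambda\}\,|h|\le\eps .
\end{equation}
Let $\bar T$ be $T$ clipped to $[-\Lambda,\Lambda]$, so that $|T^j-\bar T^j|\le T^2\ind\{|T|>\Lambda\}$ for $j=1,2$. The sets $\{T>x\}$ and $\{|T|>x\}$ belong to the class $\mathcal{C}$ of Lemma \ref{uniform}. Integrating (\ref{corrupt}) over $x$ gives $|(P_s-M_s)[\bar T^j]|\le C\Lambda^j\eps$. Since $P_s-P_v$ is a positive measure of mass $1-P_v[1]$, for every $v$ we have
\begin{equation}\label{clipped}
\big|P_v[\bar T^j]-g^*[\bar T^j]\big|\le C\Lambda^j\big(e+1-P_v[1]\big),\qquad j=1,2.
\end{equation}

We first bound the minimum of the criterion. Let $B=\nu/\eps$. Set $v_t^*=1$ if $Y_t=X_t$, the component that generated $X_t$ lies in $S$, and $\|\phi(Y_{ts})\|^2\le B$. Set $v_t^*=0$ otherwise. By (\ref{moments}), $M^\circ[\|\phi\|^2]\le C\nu$, so $M^\circ$ gives mass at most $C\eps$ to $\{\|\phi\|^2>B\}$. It follows from (\ref{vc}) that $1-P_{v^*}[1]\le Ce$. Applying (\ref{vc}) to the sets $\{T^2>\max(x,\Lambda^2),\ \|\phi\|^2\le B\}$ and integrating over $x\in[0,B]$,
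\[
P_{v^*}\big[T^2\ind\{|T|>\Lambda\}\big]\le M^\circ\big[T^2\ind\{|T|>\Lambda\}\big]+B\eps^2/\nu\le2\eps .
\]
Together with (\ref{tails}) and (\ref{clipped}), this shows that $|P_{v^*}[T^j]-g^*[T^j]|\le C\Lambda^2e$ for $j=1,2$ and all unit $u$. Hence $\mathcal{Q}(g^*,v^*)\le C\Lambda^2e$.

Now let $(\hat g,v)$ be the computed pair, so that $\mathcal{Q}(\hat g,v)\le C\Lambda^2e$, and put $\rho=\|\hat g-g^*\|_1$. By (\ref{tails}),
\[
P_v[T^2]\le\hat g[T^2]+C\Lambda^2e\le g^*[\bar T^2]+\Lambda^2\rho+C\Lambda^2e .
\]
Combining this with (\ref{clipped}) and $(T-\bar T)^2\le T^2-\bar T^2$, we obtain $P_v[(T-\bar T)^2]\le\Lambda^2\rho+C\Lambda^4e$. Also $P_v[\ind\{|T|>\Lambda\}]\le Ce$ by (\ref{corrupt}) and (\ref{tails}). By the Cauchy--Schwarz inequality,
\[
\big|P_v[T-\bar T]\big|\le C\Lambda(e\rho)^{1/2}+C\Lambda^2e .
\]
Therefore
\begin{align*}
\big|(\hat g-g^*)[T]\big|&\le\big|(\hat g-P_v)[T]\big|+\big|P_v[T-\bar T]\big|+\big|(P_v-g^*)[\bar T]\big|+\big|g^*[T-\bar T]\big|\\
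&\le C\Lambda^3e+C\Lambda(e\rho)^{1/2}.
\end{align*}
Taking the supremum over $u$ and applying Lemma \ref{witness} to $\hat g-g^*$ gives $\rho\le C\Lambda^3e+C\Lambda(e\rho)^{1/2}$. Thus $\rho\le C\Lambda^3e\le CL^{2m}e$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{init}]
Fix $i$ with $w_i\ge L^b\eta$. Apply Lemma \ref{groups} to $f-M$, which involves the $2k$ Gaussians $A_a$ and $G_j$. Let the group of $G_i$ consist of $A_a$, $a\in U$, and $G_j$, $j\in V$. If $U$ were empty, the part of $f-M$ belonging to this group would have integral at most $-w_i$. Lemma \ref{groups} bounds the modulus of that integral by $C\eta<w_i$, so $U$ is not empty.

Take a centre $H\in\{A_a:a\in U\}$ and consider this pair $(U,H)$ in the construction of $\mathcal{L}(f)$. Write $\B_HG_j=e^{\theta_j}$ and $F=\sum_{j\in V}w_je^{\theta_j}$. By Lemma \ref{groups} and (\ref{isometry}),
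\[
\|\hat F-F_{\le m_0}\|_\B\le C\eta,\qquad \|\theta_j\|_\B\le\Delta_H(G_j)\le\tfrac12,\quad j\in V.
\]
It suffices to show that each repetition succeeds with probability at least $1/2$.

Put $\vartheta_j(x_0,x_1)=\theta_j(x_0\zeta_0+x_1\zeta)$. Call $(\zeta_0,\zeta)$ \emph{good} if $|\vartheta_j|_\infty\le\Omega$ for all $j\in V$ and $|(\hat F-F_{\le m_0})(x_0\zeta_0+x_1\zeta)|_\infty\le\Omega\eta$. When $|x_0|=|x_1|=1$, the vector $x_0\zeta_0+x_1\zeta$ is distributed as $2^{1/2}\zeta$. So, by Cauchy's formula, for any polynomial $P$ of degree at most $m_0$, each coefficient of $P(x_0\zeta_0+x_1\zeta)$ has $L^2$ norm at most $2^{m_0/2}\|P\|_\B$. By (F1) with $r=L$, the pair fails to be good with probability at most $C(CL^{-m_0/2})^L\le\eps^9$. By Markov's inequality and (F2), with probability at least $0.8$ the vector $\zeta_0$ satisfies
\begin{equation}\label{zeta0}
\mathbb{P}(\text{not good}\mid\zeta_0)\le\eps^8,\qquad |\theta_j(\zeta_0)-\theta_i(\zeta_0)|\ge c\|\theta_j-\theta_i\|_\B\quad\text{for all }j\in V.
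\end{equation}
Fix such a $\zeta_0$. The first condition implies $|\theta_i(\zeta_0)|\le2\Omega$. Consider a value $y$ with $|y-\theta_i(\zeta_0)|\le\eps$ and the value $\tau\in(w_i/(4k),w_i/(2k)]$. Set $\delta=\Omega^2(\Omega\eta/w_i)^{1/N}$, and note that $\delta\ge\eps$.

Suppose the pair is good. Rounding the true $w_j$ and $\vartheta_j$ to the nets changes the objective of step 2 by at most $C\Omega^{m_0}\eps^2\le\eps$. The fitted and true mixtures therefore satisfy the hypothesis of Lemma \ref{bivariate} with $\xi=3\Omega\eta$, and $\xi/\tau\le C/L$. By that lemma some fitted exponent has weight at least $\tau$ and lies within $C\delta$ of $\vartheta_i$. Hence the exponent $\tilde\vartheta$ chosen in step 3 satisfies $|\tilde\vartheta(1,0)-\theta_i(\zeta_0)|\le C\delta$.

Since $\tilde\vartheta$ has weight at least $\tau$, Lemma \ref{bivariate} with the two mixtures interchanged gives $j\in V$ with $|\tilde\vartheta-\vartheta_j|_\infty\le C\delta$. Then $|\theta_j(\zeta_0)-\theta_i(\zeta_0)|\le C\delta$. By (\ref{zeta0}), $j$ belongs to $V_0=\{j\in V:\|\theta_j-\theta_i\|_\B\le C\delta\}$, a set that does not depend on $\zeta$. Thus, for good pairs,
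\[
|\psi(\zeta)-\theta_i(\zeta)|\le C\delta+\sum_{j\in V_0}|\theta_j(\zeta)-\theta_i(\zeta)|.
\]
In all cases $|\psi|\le2\Omega$. Using (\ref{zeta0}), (F1) and the Cauchy--Schwarz inequality for the remaining pairs,
\[
\mathbb{E}\big(|\psi(\zeta)-\theta_i(\zeta)|^2\mid\zeta_0\big)\le C\delta^2+C\Omega^2\eps^4\le C\delta^2 .
\]

The functions $\zeta^\alpha/(\alpha!)^{1/2}$ with $|\alpha|\in\{1,2\}$ are orthonormal, number at most $2d^2$, and have $\theta_i$ in their span. The projection of $\psi$ onto this span is therefore within $C\delta$ of $\theta_i$. The averages in step 4 estimate the projection with mean squared error at most $8\Omega^2\eps^4$, and so to within $\eps$ with probability at least $0.9$. Taking real parts of the coefficients does not increase the distance from $\theta_i$. With probability at least $0.7$, then, $\|\hat\theta-\theta_i\|_\B\le C\delta$. In the coordinates of $H$ we have $\Sigma_i\succeq I/2$, so the corresponding member of the list satisfies
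\[
\Delta_{G_i}(\tilde G_i)\le C\delta\le L\delta=(L^b\eta/w_i)^{1/N}.\qedhere
\]
\end{proof}

\section{Lemmas}\label{lemmas}

We use four known facts, in which the constants are absolute. In the first two, $P$ is a real or complex polynomial of degree at most $j\ge1$ in any number of independent Gaussian variables. The complex case follows from the real one by taking real and imaginary parts.
\begin{itemize}
\item[(F1)] $\|P\|_{L^r}\le r^{j/2}\|P\|_{L^2}$ for $r\ge2$ \citep[Chapter 5]{Janson}.
\item[(F2)] $\mathbb{P}(|P|<x\|P\|_{L^2})\le Cjx^{1/j}$ for $x>0$ \citep{CW}.
\item[(F3)] $c\min\{1,\Delta_H(G)\}\le\|G-H\|_1\le C\Delta_H(G)$ for Gaussians $G,H$ \citep{DMR,AAL}.
\item[(F4)] Suppose a class of sets is indexed by $W$ real parameters, and membership can be decided by at most $W$ arithmetic operations, comparisons and exponentiations. Then its VC dimension is at most $CW^4$ (\citealp{KM}; \citealp[Theorem 8.14]{AB}).
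\end{itemize}

For a polynomial $F=\sum_\alpha c_\alpha t^\alpha$ put $\|F\|_\B^2=\mathbb{E}|F(\zeta)|^2=\sum_\alpha\alpha!|c_\alpha|^2$. The map $u\mapsto\B_H(Hu)$ sends the Hermite polynomial of index $\alpha$, whose squared norm is $\alpha!$, to $t^\alpha$. Thus, if $u\in L^2(H)$ and $F_j$ is the homogeneous part of degree $j$ of $\B_H(Hu)$,
\begin{equation}\label{isometry}
\|F_j\|_\B=\|(\Pi_j^H-\Pi_{j-1}^H)u\|_H .
\end{equation}
For $\theta$ in (\ref{theta}), $\|\theta\|_\B^2=\|\mu\|^2+\frac12\|\Sigma-I\|_{\Fr}^2$. In Lemmas \ref{tail}--\ref{groups}, $G_1,\ldots,G_{2k}$ are arbitrary nonsingular Gaussians, not necessarily distinct. Sums with fewer terms are covered by repeating a Gaussian with a zero polynomial.

\begin{lemma}\label{tail}
There are $m\ge D$ and $\varrho_0\in(0,\frac14]$, depending only on $k$, such that the following hold for $\varrho\le\varrho_0$.
\begin{itemize}
\item[(i)] If $\Delta_H(G)\le\varrho$, then $\|G/H\|_H\le2$ and $\|G/H-\Pi_D^H(G/H)\|_H\le C\varrho^{(D+1)/2}$.
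\item[(ii)] If $\Delta_H(G_i)\le\varrho$ and $\deg p_i\le D$ for $i=1,\ldots,2k$, then $u=\sum_iG_ip_i/H$ satisfies
\[
\|u-\Pi_m^Hu\|_H\le C\varrho^{1/2}\|\Pi_m^Hu\|_H .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take $H=N(0,I)$. The functions concerned lie in $L^2(H)$ because $\Sigma_i\prec2I$. Write $\B_HG_i=e^{\ell_i+q_i}$ with $\ell_i$ linear and $q_i$ a quadratic form, and let $\omega=\max_i\max\{|\ell_i(\zeta)|,|q_i(\zeta)|^{1/2}\}$. By (F1),
\begin{equation}\label{omega}
\|\omega\|_{L^r}\le C(r\varrho)^{1/2},\qquad r\ge2.
\end{equation}
Let $h_j(x,y)$ be the coefficient of $\lambda^j$ in $e^{x\lambda+y\lambda^2}$, with $h_j=0$ for $j<0$. It has nonnegative coefficients, and is homogeneous of weight $j$ when $x$ and $y$ have weights one and two. Setting $\lambda=j^{1/2}$ shows that $h_l(1,1)\le e^{2j}j^{-l/2}$ for $j\ge1$ and $l\ge0$.

For (i), take all $G_i$ equal to $G$. The part of degree $j\ge1$ of $\B_HG$ satisfies $|F_j(\zeta)|\le e^{2j}j^{-j/2}\omega^j$. Hence $\|F_j\|_\B\le(C\varrho^{1/2})^j$ by (\ref{omega}), and (\ref{isometry}) gives the claim.

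For (ii), completing the square shows that $\B_H(G_ip_i)=e^{\ell_i+q_i}\tilde p_i$ with $\deg\tilde p_i\le D$. Introduce variables $x_i,y_i,z_{ie}$, for $i\le2k$ and $0\le e\le D$, with weights $1$, $2$ and $e$, and define
\[
a_j=\sum_{i,e}z_{ie}\,h_{j-e}(x_i,y_i),\qquad j\ge0.
\]
These polynomials do not depend on $d$. Each $a_j$ is linear in $z$ and homogeneous of weight $j$, and for $j\ge1$ its coefficients sum to at most $C^jj^{-j/2}$. The part $F_j(\zeta)$ of degree $j$ of $\B_H(Hu)$ is obtained from $a_j$ by substituting $\ell_i(\zeta)$, $q_i(\zeta)$ and the homogeneous parts of $\tilde p_i(\zeta)$. By Hilbert's basis theorem there is $m\ge D$ such that $a_0,\ldots,a_m$ generate the ideal $\mathcal{I}$ generated by all the $a_j$.

We need to bound the multipliers. Fix a lexicographic Gr\"obner basis of $\mathcal{I}$. Assign each variable a value at least one, and let $\|P\|_*$ be the sum of the moduli of the terms of $P$ at that point. This norm is submultiplicative. By taking the values large and rapidly decreasing in the lexicographic order, we can make the leading term of each basis element at least twice as large in norm as the rest of it.

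Now divide $P\in\mathcal{I}$ by the basis. A step that cancels a term $\sigma$ lowers the norm of the current polynomial by at least $\|\sigma\|_*/2$, and adds a term of norm at most $C\|\sigma\|_*$ to a quotient. The division ends at zero, so the quotients have norm at most $C\|P\|_*$. Expressing the basis in terms of $a_0,\ldots,a_m$, we obtain for $j>m$
\[
a_j=\sum_{l\le m}b_{jl}a_l,\qquad \|b_{jl}\|_*\le C\|a_j\|_*\le C^jj^{-j/2},
\]
where the last step uses $\deg a_j\le j+1$. By homogeneity the identity survives if we keep only those terms of $b_{jl}$ that are free of $z$ and have weight $j-l$. Therefore
\[
|F_j(\zeta)|\le C^jj^{-j/2}\sum_{l\le m}\omega^{j-l}|F_l(\zeta)|.
\]
By the Cauchy--Schwarz inequality, (\ref{omega}) and (F1), $\|\omega^{j-l}F_l\|_{L^2}\le C^j(j\varrho)^{(j-l)/2}\|F_l\|_\B$. Hence $\|F_j\|_\B\le C^j\varrho^{(j-m)/2}\|\Pi_m^Hu\|_H$. Summing over $j>m$ proves (ii) when $\varrho_0$ is small.
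\end{proof}

\begin{lemma}\label{angle}
For each $\varrho>0$ there is $\gamma(\varrho)>0$, depending only on $\varrho$ and $k$, with the following property. If $\Delta_H(G_i)\ge\varrho$ for $i=1,\ldots,2k$, then for all real polynomials $p,p_1,\ldots,p_{2k}$ of degree at most $m$,
\[
\Big\|Hp+\sum_iG_ip_i\Big\|_1\ge\gamma(\varrho)\|p\|_H .
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\varrho$. Take $H=N(0,I)$ and $Q_i=\log(G_i/H)$. The variance of $Q_i$ under $H$ is $\sigma_i^2=\frac12\|I-\Sigma_i^{-1}\|_{\Fr}^2+\|\Sigma_i^{-1}\mu_i\|^2$. If $\sigma_i\le\frac14$, then $\|\Sigma_i\|\le2$ and $\Delta_H(G_i)\le5\sigma_i$. Thus $\sigma_i\ge\min(1/4,\varrho/5)$.

Let $X,Y$ be independent draws from $H$. By (F2), with probability at least $1/2$ we have $|p(X)|\ge c\|p\|_H$ and $|Q_i(X)-Q_i(Y)|\ge c$ for all $i$. Each point of the curve $X\cos\varphi+Y\sin\varphi$ has law $H$, and along the curve polynomials become trigonometric polynomials in $\varphi$. It is therefore enough to prove that
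\begin{equation}\label{circle}
\int_0^{2\pi}|u|\ge c\sup|P|,\qquad u=P+\sum_ie^{Q_i}P_i,
\end{equation}
whenever $P,P_i$ are real trigonometric polynomials of degree at most $m$, and $Q_i$ are real trigonometric polynomials of degree at most two with $\sup|Q_i'|\ge c$.

With $\partial=d/d\varphi$ and $\mathrm{i}^2=-1$, define
\[
\mathcal{D}_i=\prod_{|l|\le n_i}\frac{\partial-Q_i'-\mathrm{i}l}{\sup|Q_i'|},\qquad n_1=m,\quad n_{i+1}=5n_i+2 .
\]
The operator $\mathcal{D}_i$ annihilates $e^{Q_i}$ times any trigonometric polynomial of degree at most $n_i$. It raises the degree of the factor multiplying any other exponential by at most $4n_i+2$. So $\mathcal{D}=\mathcal{D}_{2k}\cdots\mathcal{D}_1$ satisfies $\mathcal{D}u=\mathcal{D}P$. Its order $r$ and its coefficient functions are bounded by $C$.

Each factor of $\mathcal{D}$ has the form $\lambda(\partial-\mathrm{i}l)-V$. Here $0\le\lambda\le C$, and $V$ is a real trigonometric polynomial of degree at most two with mean zero and $\sup|V|=1$. Every operator of this form is injective on trigonometric polynomials, because multiplication by $V$ strictly raises the highest frequency. The operators form a compact family, so they are uniformly bounded below on trigonometric polynomials of bounded degree. Hence $\sup|\mathcal{D}P|\ge c\sup|P|$. By Bernstein's inequality, $|\mathcal{D}P|\ge c\sup|P|$ throughout some interval $I$ of length $c$.

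Each of $u,u',\ldots,u^{(r+1)}$ is a sum of at most $2k+1$ terms $e^{Q}\tilde P$, with $Q$ and $\tilde P$ real trigonometric polynomials of bounded degree. Such a sum either vanishes identically or has at most $C$ zeros in a period. This follows from Rolle's theorem by induction on the number of terms: dividing by one nonzero term $e^Q\tilde P$, differentiating and multiplying by $\tilde P^2$ gives a sum of the same kind with one term fewer.

Thus $I$ contains an interval $I_0$ of length $c$ on which none of these derivatives changes sign, and each $|u^{(l)}|$, $l\le r$, is monotone there. Let $I_{l+1}$ be obtained by removing length $|I_0|/(2r+4)$ from both ends of $I_l$. Monotonicity gives
\[
\sup_{I_{l+1}}|u^{(l)}|\le C\int_{I_l}|u^{(l)}|,\qquad \int_{I_{l+1}}|u^{(l+1)}|\le2\sup_{I_{l+1}}|u^{(l)}|,\qquad l=0,\ldots,r.
\]
At the midpoint of $I_0$, therefore, $|\mathcal{D}P|=|\mathcal{D}u|\le C\int_0^{2\pi}|u|$. This proves (\ref{circle}).
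\end{proof}

\begin{lemma}\label{groups}
Any Gaussians $G_1,\ldots,G_{2k}$ can be partitioned into groups with the following property. Choose any member $H_E$ of each group $E$ as its centre. Then $\Delta_{H_E}(G_i)\le\frac12$ for $i\in E$. Moreover, for all real polynomials $p_i$ of degree at most $D$, the functions $g=\sum_iG_ip_i$ and $u_E=\sum_{i\in E}G_ip_i/H_E$ satisfy
\[
\|u_E\|_{H_E}\le C\|g\|_1,\qquad \|u_E-\Pi_m^{H_E}u_E\|_{H_E}\le\frac{\|g\|_1}{4k^2}.
\]
\end{lemma}

\begin{proof}
Choose constants $r_1>r_2>\cdots>r_{2k^2+1}>0$, each sufficiently small in terms of its predecessor and at most half of it. There are fewer than $2k^2$ distances $\|G_i-G_j\|_1$, so some interval $(r_{l+1},r_l]$ contains none of them. Being within distance $r_{l+1}$ is then an equivalence relation, and we take its classes as the groups. By (F3), $\Delta_{H_E}(G_i)\le Cr_{l+1}\le\varrho_0$ for $i\in E$, and $\Delta_{H_E}(G_i)\ge cr_l$ for $i\notin E$.

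Write $p=\Pi_m^{H_E}u_E$. Lemma \ref{tail}(ii) gives $\|u_E-p\|_{H_E}\le Cr_{l+1}^{1/2}\|p\|_{H_E}$. Since $g-H_E(u_E-p)=H_Ep+\sum_{i\notin E}G_ip_i$, Lemma \ref{angle} gives
\[
\|g\|_1\ge\big\{\gamma(cr_l)-Cr_{l+1}^{1/2}\big\}\|p\|_{H_E}.
\]
Both claims follow when $r_{l+1}^{1/2}$ is a small enough multiple of $\gamma(cr_l)$.
\end{proof}

\begin{lemma}\label{witness}
If $g=\sum_{a=1}^kA_ap_a$ for real polynomials of degree at most $D$, then $\|g\|_1\le C\|g[\phi]\|$.
\end{lemma}

\begin{proof}
Let $\langle h,h'\rangle=\int hh'/\bar A$, with associated norm $\|\cdot\|_\circ$, so that $\|g\|_1\le k^{1/2}\|g\|_\circ$. Apply Lemma \ref{groups} to the $A_a$ and put $\tilde g=\sum_EH_E\Pi_m^{H_E}u_E$. Because $H_E\le\bar A$, we have $\|g-\tilde g\|_\circ\le\|g\|_1/(4k)\le\|g\|_\circ/2$. Hence
\[
g[\tilde g/\bar A]=\langle g,\tilde g\rangle\ge\tfrac12\|g\|_\circ^2\ge\|g\|_1^2/(2k).
\]
Each $H_E$ is one of the $A_a$, so $\tilde g/\bar A=u^\top\phi$ for a vector $u$ with $\|u\|\le C\|g\|_1$. The result follows.
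\end{proof}

\begin{lemma}\label{bivariate}
For $j=1,\ldots,k$, let $w_j,\tilde w_j\ge0$, and let $\vartheta_j,\tilde\vartheta_j$ be exponents whose coefficients are bounded in modulus by $\Omega\ge1$. Suppose that, for some $\xi>0$,
\[
\Big|\Big(\sum_jw_je^{\vartheta_j}-\sum_j\tilde w_je^{\tilde\vartheta_j}\Big)_{\le m_0}\Big|_\infty\le\xi .
\]
If $\xi\le cw_i$, there is $j$ with $\tilde w_j\ge w_i/(2k)$ and $|\tilde\vartheta_j-\vartheta_i|_\infty\le C\Omega^2(\xi/w_i)^{1/N}$.
\end{lemma}

\begin{proof}
Dividing both variables by $\Omega$ reduces the problem to $\Omega=1$. Multiplying by $e^{-\vartheta_i}$, we may then assume that $\vartheta_i=0$, that all exponents are bounded by $C$, and that the hypothesis holds with $C\xi$.

Next we restrict to a line. For an exponent $\vartheta$, the two coefficients of $x\mapsto\vartheta(x,tx)$ are polynomials in $t$ of degree at most two, whose own coefficients are those of $\vartheta$. By Lagrange interpolation, they can both be smaller than $c|\vartheta|_\infty$ for at most two of any $4k+1$ equally spaced points spanning $[0,1]$. So some such $t$ preserves the sizes of all $2k$ exponents up to constants. We may therefore assume that the exponents are polynomials in one variable $x$.

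Put $\delta=(\xi/w_i)^{1/N}$ and $r_l=\delta^{(K+1)^l}$. One of the $2k$ intervals $(r_{l+1},r_l]$, $0\le l<2k$, contains the norm of no exponent. Write $r=r_l$, so that $r\le\delta$ and $\xi\le w_ir^{K+1}$. Call an exponent \emph{near} if its norm is at most $r^{K+1}$. Let $\psi_1,\psi_2,\ldots$ be the others, whose norms exceed $r$.

Let $\mathcal{D}$ be the result of applying $(\partial-\psi_j')^{2^{j-1}}$ for $j=1,2,\ldots$ in turn, where $\partial=d/dx$. Before the $j$th application each exponential carries a polynomial factor of degree less than $2^{j-1}$, so $\mathcal{D}$ annihilates every $e^{\psi_j}$. It has fewer than $4^k$ first-order factors.

We claim that $|P'-\psi_j'P|_\infty\ge cr^{4^k+2}|P|_\infty$ when $\deg P\le4^k$. Let $\|\cdot\|_{(T)}$ be the supremum on the circle $|x|=T\ge1$. Then $\|\psi_j'P\|_{(T)}\ge c\|\psi_j'\|_{(T)}\|P\|_{(T)}\ge cr\|P\|_{(T)}$, where $c$ exists by compactness and does not depend on $T$ by scaling. Also $\|P'\|_{(T)}\le4^k\|P\|_{(T)}/T$. Taking $T=C/r$ gives $\|P'-\psi_j'P\|_{(T)}\ge cr|P|_\infty$. The claim follows because the left side is at most $CT^{4^k+1}|P'-\psi_j'P|_\infty$. Consequently $\mathcal{D}1$ is a polynomial of degree less than $4^k$ with $|\mathcal{D}1|_\infty\ge cr^K$.

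Let $W\ge w_i$ and $\tilde W$ be the total weights of the near exponents in the two mixtures. Apply $\mathcal{D}$ to the difference of the mixtures. Since $m_0=2\cdot4^k$, the Taylor coefficients of the result up to degree $4^k$ are at most $C\xi$. They also agree with those of $(W-\tilde W)\mathcal{D}1$ to within $Cr^{K+1}(W+\tilde W)$. Hence
\[
cr^K|W-\tilde W|\le C\xi+Cr^{K+1}(W+\tilde W)\le Cr^{K+1}(W+\tilde W).
\]
As $r\le\delta$ is small, $\tilde W\ge W/2$. Some near $\tilde\vartheta_j$ therefore has weight at least $w_i/(2k)$, and its norm is at most $\delta$.
\end{proof}

Call a set \emph{basic} if it has the form $\{x:\sum_{j\le2k^2}e^{Q_j(x)}p_j(x)>0\}$ for real polynomials with $\deg Q_j\le2$ and $\deg p_j\le2m$. Multiplying through by $\bar A$ or $\bar A^2$ shows that $\{u^\top\phi>x\}$ and $\{\|\phi\|^2>x\}$ are basic. So is $\{g>g'\}$ for any two expansions. Let $\mathcal{C}$ consist of the Boolean combinations of three basic sets, and let $\iota_t$ be the component that generated $X_t$.

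\begin{lemma}\label{uniform}
Under Assumptions \ref{a1}--\ref{a3}, the following hold on an event of probability at least $1-\beta/2$.
\begin{itemize}
\item[(i)] For all $s>0$, $E\in\mathcal{C}$ and $S\subseteq\{1,\ldots,k\}$,
\begin{gather}
\Big|\frac1n\sum_{t=1}^n\ind\{\iota_t\in S,\ X_t+s^{1/2}Z_t\in E\}-\sum_{i\in S}w_iG_{is}[\ind_E]\Big|\le\frac{\eps^2}{\nu},\label{vc}\\
\big|(P_s-M_s)[\ind_E]\big|\le2\eps.\label{corrupt}
\end{gather}
\item[(ii)] If $f$ is selected at level $s$ among any finite family of expansions $g_j$, then
\[
\|f-M_s\|_1\le5\min_j\|g_j-M_s\|_1+10\eps .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Regard $s^{1/2}$, $S$ and the polynomial coefficients as parameters. By (F4), the sets of triples $(\iota_t,X_t,Z_t)$ that appear in (\ref{vc}) form a class of VC dimension at most $(2d)^C$. The Vapnik--Chervonenkis inequality and Assumption \ref{a3} give (\ref{vc}), and Assumption \ref{a2} then gives (\ref{corrupt}).

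For (ii), which is the argument of \citet{Yatracos}, (\ref{corrupt}) implies $\mathcal{S}(g_j)\le\|g_j-M_s\|_1+2\eps$. Integrating $f-g_j$ over $\{f>g_j\}$ and $\{g_j>f\}$ gives
\[
\|f-g_j\|_1\le2\mathcal{S}(f)+2\mathcal{S}(g_j)\le4\mathcal{S}(g_j)+2\eps .
\]
The triangle inequality completes the proof.
\end{proof}

\end{document}
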